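\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks[4]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\p}{\partial}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\ltr}{\langle t\rangle}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Ll}{\mathcal L}
\newcommand{\N}{\mathcal N}
\newcommand{\Pf}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\U}{\mathcal U}
\newcommand{\zet}{\tilde\zeta}

\begin{document}
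\title[Optimal Gevrey index and lifespan for MHD boundary layers]{Optimal Gevrey index and lifespan for small solutions of MHD boundary layer equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two dimensional MHD boundary layer with zero outflow and no structural assumption. For every ratio of the diffusivities and every $1\le\si\le\frac32$, Gevrey $\si$ data of size $\ep$ give solutions that exist and decay up to time $\exp(c\ep^{-1/\si})$. This time scale is optimal in the periodic case. For every $\si>\frac32$ a tearing instability makes the equations ill-posed, linearly and, in the periodic case, nonlinearly. Thus the optimal Gevrey index is $\frac32$, not $2$. We also find arbitrarily small analytic data of zero vertical mean whose solutions blow up. Consequently the global existence theorem stated in \cite{TW} does not hold, and our results replace it.
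\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega=\X\times\R_+$, where $\X=\R$ or $\X=\T=\R/2\pi\mathbb Z$. We consider the MHD boundary layer equations with zero outflow (see \cite{GP,LXY1}),
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&(\p_t+u\p_x+v\p_y-\p_y^2)u=(b\p_x+h\p_y)b,\\
&(\p_t+u\p_x+v\p_y-\ka\p_y^2)b=(b\p_x+h\p_y)u,
\end{aligned}\right.
\end{equation}
together with
\begin{equation}\label{cb}
\left\{\begin{aligned}
&\p_xu+\p_yv=\p_xb+\p_yh=0,\qquad (u,b)|_{t=0}=(u_0,b_0),\\
&(u,v,\p_yb,h)|_{y=0}=0,\qquad (u,b)|_{y\to+\infty}=0.
\end{aligned}\right.
\end{equation}
Here $(u,v)$ is the velocity, $(b,h)$ is the magnetic field, and $\ka>0$ is the ratio of resistivity to viscosity. The usual evolution equation for $h$ follows from the one for $b$.

For $b=0$ this is the Prandtl equation. Without monotonicity it is locally solvable for analytic data \cite{SC} and for Gevrey $2$ data \cite{DG,LMY}. The index $2$ matches the growth $e^{c\sqrt kt}$ at frequency $k$ found by G\'erard-Varet and Dormy \cite{GD}; see \cite{DK} for Hadamard ill-posedness of the linearized equation in Gevrey $4$. Large solutions can blow up \cite{EE,KVW}. For small analytic data, Zhang and Zhang \cite{ZZ} obtained a polynomial lifespan, and Ignatova and Vicol \cite{IV} reached $\exp(\ep^{-1}/\log\ep^{-1})$. Global existence for small data of zero vertical mean is stated in \cite{PZ} for analytic data and in \cite{WWZ} for Gevrey $2$ data.

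For the MHD system, a nonvanishing tangential field gives well-posedness in Sobolev spaces \cite{LXY1}. The Prandtl instability survives where the field is sufficiently degenerate \cite{LXY2,ZW}. With no structural assumption, Li and Yang \cite{LY} proved local well-posedness for Gevrey indices $\si\le\frac32$. They asked for the optimal index and suggested that it may be $2$; see also \cite{LXYa}. For small analytic data a lifespan bound is given in \cite{XY}, and global existence is stated in \cite{LZ}. Tan and Wu \cite{TW} state global existence for small Gevrey $\frac32$ data of zero vertical mean when $0<\ka<2$.

The natural goal after \cite{TW} is a global theorem in Gevrey $2$ for all $\ka>0$. We show that it fails for two independent reasons, and we prove the sharp statement that remains. First, a simple zero of the tangential field produces growth at the rate $k^{2/3}$, so no index above $\frac32$ is possible. Second, solutions from small data need not be global, even under the hypotheses of \cite{TW}. The correct time scale for Gevrey $\si$ data of size $\ep$ is $\log T\sim\ep^{-1/\si}$.

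Several ideas come from earlier work. The existence proof uses the auxiliary function of \cite{DG,LMY}, the cancellation for the Lorentz force found in \cite{LY}, a decreasing Gevrey radius as in \cite{Ch,TW}, and self-similar variables as in \cite{GW}. The rate $k^{2/3}$ is known to plasma physicists as that of the resistive internal kink, a limiting form of the tearing mode \cite{FKR,Co,Po}. We prove it for a time-dependent boundary layer by means of an indefinite energy. There we divide by the background field as in \cite{LXY1}, and we take a locally polynomial initial profile as in \cite{DK}. The blow-up proof combines the reduction to an axis of symmetry \cite{EE} with the test function method of \cite{IS}.

Section \ref{s2} contains the statements and a lemma on the heat flow. In Section \ref{s3} we deduce the existence theorem from two a priori estimates, which are proved in Sections \ref{s4} and \ref{s5}. Sections \ref{s6}, \ref{s7} and \ref{s8} treat ill-posedness, blow-up and the optimality of the time scale.

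\section{Main Results and Preliminary}\label{s2}
\subsection{Notation}
We write $\ltr=1+t$, $[\xi]=(1+\xi^2)^{1/2}$ and $If=\int_0^yf\,dy'$. Thus $v=-\p_xIu$ and $h=-\p_xIb$. The space $X^j$ has the norm $\|(1+y^2)f\|_{H^j(\R_+)}$, so that
\begin{equation}\label{emb}
\|f\|_{L^\infty}\lesssim\|f\|_{X^1},\qquad \|If\|_{L^\infty}\lesssim\|f\|_{X^0}.
\end{equation}
For $\si\ge1$ and $\de>0$, the Gevrey space $G^\si_\de$ is defined by
\[
\|f\|_{G^\si_\de}=\big\|e^{\de[D_x]^{1/\si}}f\big\|_{L^2_x(X^2)}.
\]
We call $(u_0,b_0)$ \emph{admissible} if $u_0=\p_yb_0=0$ at $y=0$ and $\int_0^\infty b_0\,dy=0$. The last condition is preserved by \eqref{mhd}--\eqref{cb}. We measure solutions by
\[
E_{\si,\de}(t)=\big\|\ltr\,(u,b)(t,x,\ltr^{1/2}y)\big\|_{G^\si_\de}.
\]
In particular $|u|+|b|\lesssim\ltr^{-1}E_{\si,\de}(t)$.

\subsection{Main results}
\begin{Theorem}[Existence]\label{th1}
Let $\X=\R$ or $\T$, $\ka>0$, $1\le\si\le\frac32$ and $\de>0$. There are $\ep_0,c,C>0$ with the following property. If $(u_0,b_0)$ is admissible and $\|(u_0,b_0)\|_{G^\si_\de}\le\ep\le\ep_0$, then \eqref{mhd}--\eqref{cb} has a solution with
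\begin{equation}\label{main}
E_{\si,\de/2}(t)\le C\ep\qquad\text{for }0\le t\le\exp(c\ep^{-1/\si}).
\end{equation}
Moreover, for any $T,\de'>0$, solutions in $L^\infty(0,T;G^{3/2}_{\de'})$ are uniquely determined by their data.
\end{Theorem}

\begin{Theorem}[The index $\frac32$ is optimal]\label{th2}
There is $b_*\in C_c^\infty(\R_+)$ with $\int b_*=0$ such that the following holds for all $\ka,\beta>0$. Let $(0,b^s(t,y))$ be the shear solution with $b^s(0)=\beta b_*$.

\textbf{1)} Let $\X=\R$ or $\T$. There are admissible data, belonging to $G^\si_\de$ for all $\si>\frac32$ and $\de>0$, for which the system linearized at $(0,b^s)$ has no weak solution in $L^2((0,T)\times\Omega)$ for any $T>0$.

\textbf{2)} Let $\X=\T$. There are admissible $\frac{2\pi}k$-periodic data $(0,b_0^k)$, analytic in $x$, which converge to $(0,\beta b_*)$ in $G^\si_\de$ for all $\si>\frac32$ and $\de>0$, and which have the following property. Given any $\si'\ge1$ and $\de'>0$, for all large $k$ the problem \eqref{mhd}--\eqref{cb} has no $\frac{2\pi}k$-periodic solution with
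\begin{equation}\label{infl}
\sup_{0\le t\le(\log k)^{-2}}\|(u,b)(t)\|_{G^{\si'}_{\de'}}\le k.
\end{equation}
\end{Theorem}

In any class where solutions are unique, they inherit the period of the data. Since $\beta$ is arbitrary, part 2) excludes well-posedness for $\si>\frac32$ even for small data, short times, and an arbitrary loss of radius and index. The data are smooth and supported in $\frac12\le y\le\frac32$, and they converge with any number of normal derivatives and any weight.

\begin{Theorem}[Blow-up for small data]\label{th3}
Let $\X=\R$ or $\T$. Let $(u,0)$ solve \eqref{mhd}--\eqref{cb} on $[0,T)$, with $u$ odd in $x$, $u\in L^\infty_{loc}([0,T);H^3_xL^2_y)$ and $\p_yu\in L^2_{loc}([0,T);H^3_xL^2_y)$. Put $a_0=-\p_xu_0(0,\cdot)$, and assume that $ya_0\in L^1$ and $m_0=\int_0^\infty ya_0\,dy>0$. Then
\[
T\le R_0^2\exp(C/m_0),
\]
where $C$ is an absolute constant and $R_0$ depends only on $a_0/m_0$.
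\end{Theorem}

\begin{Theorem}[The time scale is optimal]\label{th4}
Let $\X=\T$, $\ka>0$, $1\le\si\le\frac32$ and $\de,\de'>0$. There is $C>0$ such that, for every small $\ep$, some admissible data with $\|(u_0,b_0)\|_{G^\si_\de}\le\ep$ have no solution satisfying $E_{\si,\de'}(t)\le1$ on $[0,\exp(C\ep^{-1/\si})]$.
\end{Theorem}

\begin{Remark}
Take $0\le\omega\in C_c^\infty(\R_+)$, $\omega\ne0$, and
\[
u_0=\ep\,xe^{-x^2}\omega'(y),\qquad b_0=0.
\]
For small $\ep$ these data satisfy all hypotheses of \cite[Theorem 2.1]{TW}. The unique global solution asserted there would be odd in $x$ and have $b\equiv0$, by symmetry. But $m_0=\ep\int\omega>0$, which contradicts Theorem \ref{th3}. The same data contradict the case $f=0$ of \cite[Theorem 1.1]{PZ}. (We refer to the arXiv versions of both papers.)

Both proofs use $\int_0^\infty u\,dy=0$ at positive times. In \cite{PZ} this is derived by omitting the value of $v$ at $y=+\infty$. In fact
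\[
\p_t\int_0^\infty u\,dy=-\p_yu|_{y=0}-\p_x\int_0^\infty(u^2-b^2)\,dy,
\]
and the condition is not preserved even by the heat equation.
\end{Remark}

\begin{Remark}
We use the perfectly conducting wall of \cite{LXY1,LY}. In \cite{TW}, the conditions $b=h=0$ at $y=0$ are imposed together with the evolution equation for $h$. At $y=0$ that equation then reads $\p_x\p_yb=0$. So every square integrable solution of that problem also solves \eqref{mhd}--\eqref{cb}. Theorem \ref{th3} does not involve the magnetic boundary condition. Compared with \cite{TW}, Theorem \ref{th1} allows every $\ka>0$, uses a polynomial weight instead of a Gaussian one, and needs no condition on $\int u_0\,dy$.
\end{Remark}

\begin{Remark}
Theorem \ref{th2} 2) and Theorem \ref{th4} perturb shear flows, and we prove them only on $\T$. On $\R$, Theorem \ref{th3} shows that the time in \eqref{main} is optimal for $\si=1$, and that it cannot exceed $\exp(C/\ep)$ for any $\si$. Theorem \ref{th4} asserts the loss of the Gevrey bound, not the formation of a singularity.
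\end{Remark}

\subsection{The heat flow in self-similar variables}
Put $\A_\nu=\nu\p_y^2+\frac y2\p_y+1$ and $\bar U=ye^{-y^2/4}$. Let $S(\tau)=e^{\tau\A_\nu}$, taken either with the Dirichlet condition, or with the Neumann condition on functions of zero integral.

\begin{Lemma}\label{heat}
For all $\tau>0$,
\[
\|S(\tau)f\|_{X^0}\lesssim\|f\|_{X^0},\qquad \|S(\tau)f\|_{X^{j+1}}\lesssim(1+\tau^{-3/4})\|f\|_{X^j}\quad(j=0,1).
\]
Also $\|S(\tau)f\|_{X^2}\lesssim\|f\|_{X^2}$ if $f$ satisfies the boundary condition. In the Dirichlet case with $\nu=1$,
\begin{equation}\label{gap}
\Big\|S(\tau)f-\frac{\int yf}{\int y\bar U}\,\bar U\Big\|_{X^0}\lesssim e^{-\tau/4}\|f\|_{X^0}.
\end{equation}
\end{Lemma}
\begin{proof}
Extend $f$ to $\R$ as an odd, respectively even, function. For $\tau\le1$, $S(\tau)$ is a heat flow followed by a bounded dilation, and the estimates follow from the heat kernel. The power $\tau^{-3/4}$ accounts for the jump of the odd extension when $f(0)\ne0$.

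For $\tau\ge\frac12$ use
\[
\widehat{S(\tau)f}(\eta)=e^{\tau/2}\hat f(e^{-\tau/2}\eta)\,e^{-\nu(1-e^{-\tau})\eta^2}.
\]
In both cases $\hat f(0)=0$. Hence $e^{\tau/2}\hat f(e^{-\tau/2}\eta)-\hat f'(0)\eta$ vanishes at $0$ together with its derivative, and its second derivative has $L^2$ norm $e^{-\tau/4}\|\hat f''\|_{L^2}$. The $X^0$ norm is equivalent to the $H^2$ norm of the Fourier transform, so we obtain the $X^0$ bound and \eqref{gap}. The other bounds follow from the semigroup property.
\end{proof}

\section{Sketch of the Proof of Theorem \ref{th1}}\label{s3}
\subsection{New formulation of the equations}
Let $s=1/\si\in[\frac23,1]$ and let $0<\mu\le1$ be a parameter. Set
\[
(u,b)(t,x,y)=\mu\ltr^{-1}W(\tau,x,\ltr^{-1/2}y),\qquad W=(U,B),\qquad\tau=\log\ltr.
\]
We call the new normal variable $y$ again. Put $\p=\mu\p_x$, $\Q(F,G)=F\p G-(\p IF)G_y$ and $\A=\operatorname{diag}(\A_1,\A_\ka)$. The problem becomes
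\begin{equation}\label{W}
\p_\tau W-\A W=\N(W):=\big(\Q(B,B)-\Q(U,U),\ \Q(B,U)-\Q(U,B)\big),
\end{equation}
with $U=B_y=0$ at $y=0$.

To construct solutions, we replace $\p$ by the bounded skew-adjoint operator
\begin{equation}\label{trunc}
\p=i\mu\,m(D_x),\qquad m(\xi)=\max\{-q,\min\{\xi,q\}\},\qquad q\ge1.
\end{equation}
All constants will be independent of $q$ and $\mu$. The second component of $\N(W)$ equals $\p_y(B\p IU-U\p IB)$, so $\int B\,dy=0$ is still preserved.

Given $\de_0>0$ and $\Ga\ge1$, define
\[
\Lambda=(\mu[D_x])^s,\qquad K=\Ga^{1/2}[\mu D_x]^{1/3},\qquad \Phi=(\de_0-\Ga\mu^s\tau)[D_x]^s.
\]
As Fourier multipliers they satisfy
\begin{equation}\label{K}
|\p|\le\Ga^{-3/2}K^3,\qquad \Ga\le K^2\le\Ga(1+\Lambda).
\end{equation}
We work on an interval $[0,\tau_1]$ with $\Ga\mu^s\tau_1\le\de_0$, and use the norms
\[
|f|_{r,j}=\|e^\Phi[D_x]^rf\|_{L^2_x(X^j)},\qquad \|f\|_j=\big\||f|_{0,j}\big\|_{L^2(0,\tau_1)}.
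\]
Below, all functions are assumed to have finite norms for every $r$. This is used only to justify the computations.

For $\nu\in\{1,\ka\}$ let $\Ll_\nu=\p_\tau+\Ga+U\p-\frac y2\p_y-\nu\p_y^2$. Up to a damping term, the principal part of the linearization of \eqref{W} is
\begin{equation}\label{lin}
\left\{\begin{aligned}
\Ll_1w_1-U_y\p Iw_1&=P+f_1,& P&:=B\p w_2-B_y\p Iw_2,\\
\Ll_\ka w_2-B_y\p Iw_1&=N+f_2,& N&:=B\p w_1-U_y\p Iw_2,
\end{aligned}\right.
\end{equation}
with $w_1=\p_yw_2=0$ at $y=0$.

\subsection{The a priori estimates}
In both propositions $\p$ is given by \eqref{trunc}. In the first one, $W$ need not solve \eqref{W}.

\begin{Proposition}\label{p1}
Let $W$ be real, with $U=B_y=0$ at $y=0$ and
\[
\sup_{\tau\le\tau_1}\big(|W|_{3,2}+|(\p_\tau-\A)W|_{3,1}\big)\le M_0.
\]
There are $\Ga_0$ and $C$, depending only on $\ka,\de_0,M_0$, such that for $\Ga\ge\Ga_0$ the solutions of \eqref{lin} satisfy
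\[
\|w\|_1\le C\big(|w(0)|_{1,0}+\|K^{-1}f\|_0+\Ga^{-3/2}\|f\|_0\big).
\]
\end{Proposition}

\begin{Proposition}\label{p2}
There are $\Ga,\eta_*,C>0$, depending only on $\ka$ and $\de_0$, with the following property. Let $W$ solve \eqref{W} with admissible data, and put $\eta=|W(0)|_{8,2}$ and $\E=\sup_{\tau\le\tau_1}|W|_{4,2}$. If $\eta,\E\le\eta_*$, then
\[
\E\le C\eta+C\eta^{1/3}\E.
\]
\end{Proposition}

\subsection{Proof of Theorem \ref{th1}}
\emph{Existence.} Take $\de_0=\frac34\de$, and $\Ga$ as in Proposition \ref{p2}. Fix $\eta_0<\eta_*$ with $C\eta_0^{1/3}\le\frac12$ and $2C\eta_0<\eta_*$. Let $\mu=C_\de\ep/\eta_0$, where $C_\de$ is so large that $|W(0)|_{8,2}\le\eta_0$. For small $\ep$ we have $\mu\le1$.

For fixed $q$, \eqref{emb} and the subadditivity of $[\xi]^s$ give $|\N(W)|_{r,1}\le C_{q,r}|W|_{1,2}|W|_{r,2}$ for $r\ge1$, and the analogous bilinear bound. By Lemma \ref{heat} and Picard iteration, the truncated problem has a local solution. It can be continued, with all norms $|W|_{r,2}$ finite and continuous, as long as $|W|_{4,2}$ stays bounded.

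Proposition \ref{p2} and continuity give $|W|_{4,2}\le2C\eta_0$ up to the time $\tau_1=\de/(4\Ga\mu^s)$. On this interval the radius is at least $\de/2$. The equation also bounds $\p_\tau W$, locally in $y$ and uniformly in $q$. Hence a subsequence converges as $q\to\infty$, weakly-$*$ in $L^\infty(0,\tau_1;G^\si_{\de/2})$ and strongly in $L^2_{loc}$ together with its first spatial derivatives. The limit solves \eqref{W} with $\p=\mu\p_x$, and \eqref{main} follows.

\emph{Uniqueness.} Take $\mu=1$, $s=\frac23$ and $\de_0=\de'/2$. Let $W^1,W^2$ be two solutions with the same data, and put $W=\frac12(W^1+W^2)$ and $w=e^{-\Ga\tau}(W^1-W^2)$. Then $W$ satisfies the hypothesis of Proposition \ref{p1} with $M_0$ independent of $\Ga$.

Since $\N$ is quadratic, $w$ solves \eqref{lin}, with $\p$ as in \eqref{trunc} and $f=f'+f^q$. Here $f'$ consists of $w$ and the terms in which $\p_x$ falls on $W$, so $\|f'\|_0\lesssim\|w\|_1$. The term $f^q$ comes from $\p_x-\p$, and $\|f^q\|_0\to0$ as $q\to\infty$. Proposition \ref{p1} gives $\|w\|_1\le C\Ga^{-1/2}\|w\|_1$. For large $\Ga$ we obtain $w=0$ on $[0,\de_0/\Ga]$, and the argument can be repeated with the same step. \hfill$\square$

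\section{The Gevrey Estimates of the Linearized System}\label{s4}
In this section, constants depend on $\ka,\de_0,M_0$ but not on $\Ga$. We denote by $(\cdot,\cdot)$ the real part of the inner product of $L^2_x(X^0)$.

\begin{Lemma}\label{prod}
Let $|\theta|\le3$, and let $T_F$ be either multiplication by $F$ or the commutator $[\p,F]$. Then
\[
|K^\theta T_Fg|_{0,0}\lesssim|F|_{3,i}|K^\theta g|_{0,1-i}\quad(i=0,1),\qquad |K^\theta T_FIg|_{0,0}\lesssim|F|_{3,0}|K^\theta g|_{0,0}.
\]
If $F$ is real and $M=e^\Phi K^\theta$, then
\begin{equation}\label{sym}
|(MF\p g,Mg')+(MF\p g',Mg)|\lesssim|F|_{3,1}|\Lambda^{1/2}K^\theta g|_{0,0}|\Lambda^{1/2}K^\theta g'|_{0,0}.
\end{equation}
\end{Lemma}
\begin{proof}
Write $\rho=M(\xi)/M(\eta)$ and $\omega=\xi-\eta$. We have $\rho^{\pm1}\lesssim e^{\Phi(\omega)}[\omega]$ and $|m(\xi)-m(\eta)|\le|\omega|$. The first two bounds follow from \eqref{emb}, Young's inequality and $[\omega]^{-1}\in L^2$.

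As a form in $Mg$ and $Mg'$, the left side of \eqref{sym} has the kernel
\[
i\mu\hat F(\omega,y)\big(m(\eta)\rho-m(\xi)\rho^{-1}\big).
\]
If $[\eta]\le2|\omega|$, the last factor is $O([\omega]^2e^{\Phi(\omega)})$. Otherwise $[\xi]\sim[\eta]$ and $|\log\rho|\lesssim|\omega|[\eta]^{s-1}$. Then $|\rho^{\pm1}-1|\lesssim|\omega|[\eta]^{s-1}e^{\Phi(\omega)}$, and the last factor is $O(|\omega|[\eta]^se^{\Phi(\omega)})$. In both cases it is $O([\xi]^{s/2}[\eta]^{s/2}[\omega]^2e^{\Phi(\omega)})$. Since $\mu\le\mu^s$, we obtain \eqref{sym}.
\end{proof}

\begin{Lemma}\label{energy}
Let $\theta\in\{-2,-1,0\}$ and let $\Ga$ be large. Suppose that $\Ll_\nu g=F$, or that $g=(g_1,g_2)$ solves
\[
\Ll_\ka g_1-B\p g_2=F_1,\qquad \Ll_1g_2-B\p g_1=F_2.
\]
Suppose that each component satisfies the homogeneous Dirichlet or Neumann condition. Then
\[
\|K^{\theta+1}g\|_0+\|K^\theta g\|_1\lesssim|K^\theta g(0)|_{0,0}+\|K^{\theta-1}F\|_0.
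\]
\end{Lemma}
\begin{proof}
Apply $M=e^\Phi K^\theta$ and take the inner product with $Mg$. The drift $-\frac y2\p_y$ gives a nonnegative term, because $y(1+y^2)^2$ is increasing. The terms containing $U\p$ and $B\p$ are bounded by \eqref{sym}. Since $\p_\tau\Phi=-\Ga\Lambda$, we get
\[
\frac12\frac d{d\tau}|K^\theta g|_{0,0}^2+(\Ga-C)|(1+\Lambda)^{1/2}K^\theta g|_{0,0}^2+c|K^\theta g|_{0,1}^2\le|K^{\theta-1}F|_{0,0}|K^{\theta+1}g|_{0,0}.
\]
Now use \eqref{K} and integrate in time.
\end{proof}

\textbf{Proof of Proposition \ref{p1}.}
We first record two commutator identities:
\[
[\Ll_\nu,F]g=(F_\tau-\A_\nu F+F)g+U[\p,F]g-2\nu F_yg_y,\qquad [\Ll_\nu,\p]=-[\p,U]\p.
\]
Also $(\p_\tau-\A_\nu)F_y=\p_y(\p_\tau-\A_\nu)F+\frac12F_y$ and $\A_\ka-\A_1=(\ka-1)\p_y^2$. So the hypothesis on $W$ and Lemma \ref{prod} give, for $|\theta|\le3$,
\begin{equation}\label{comm}
\|K^\theta[\Ll_\nu,B]g\|_0+\|K^\theta[\Ll_1,U_y]Ig\|_0+\|K^\theta[\Ll_\ka,B_y]Ig\|_0\lesssim\|K^\theta g\|_1.
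\end{equation}
The equations below are understood in the weak sense, which is all that Lemma \ref{energy} requires. For unknowns with the Neumann condition, they can be checked in distributions after even reflection in $y$.

\emph{Step 1. The auxiliary function.} Let $\U$ solve
\[
\Ll_1\U-\tfrac12\U+U_y\p I\U=\p w_1,\qquad \p_y\U|_{y=0}=0,\qquad \U|_{\tau=0}=0.
\]
This is a standard linear parabolic problem, since $\p$ is bounded. Integrating in $y$ gives $\Ll_1I\U=\p Iw_1$. Define
\[
\zeta=w_1-U_yI\U,\qquad\zet=w_2-B_yI\U,
\]
and put $Y=\|\U\|_0+\|K^{-1}\U\|_1$ and $Z=\|K(\zeta,\zet)\|_0+\|(\zeta,\zet)\|_1$. By Lemma \ref{prod},
\begin{equation}\label{e0}
\|w\|_1\lesssim Y+Z.
\end{equation}
The equation for $\U$ can be written as $\Ll_1\U=\p\zeta+[\p,U_y]I\U+\frac12\U$. Lemma \ref{energy} with $\theta=-1$ and \eqref{K} give
\begin{equation}\label{e1}
Y\lesssim\Ga^{-3/2}Z+\Ga^{-1}Y.
\end{equation}

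\emph{Step 2. The functions $\zeta$ and $\zet$.} The terms containing $\p Iw_1$ cancel, and we find
\[
\Ll_1\zeta=P+f_1-[\Ll_1,U_y]I\U,\qquad \Ll_\ka\zet=N+f_2-[\Ll_\ka,B_y]I\U+(\ka-1)B_y\U_y.
\]
At $y=0$ we have $\zeta=\p_y\zet=0$. Lemma \ref{energy} with $\theta=0$ and \eqref{comm} give
\begin{equation}\label{e2}
Z\lesssim|w(0)|_{0,0}+\|K^{-1}(P,N)\|_0+\|K^{-1}f\|_0+Y.
\end{equation}

\emph{Step 3. The functions $P$ and $N$.} Integrate the second equation of \eqref{lin} in $y$. By the Neumann condition,
\[
\Ll_\ka Iw_2=B\p Iw_1+I\tilde f,\qquad\tilde f=f_2-\tfrac12w_2.
\]
Write $\psi=\p Iw_1$. Then
\begin{align*}
\Ll_\ka P-B\p N={}&B\p(B_y\psi)-B_y\p(B\psi)+B\p f_2-B_y\p I\tilde f\\
&+[\Ll_\ka,B\p]w_2-[\Ll_\ka,B_y\p]Iw_2,\\
\Ll_1N-B\p P={}&B\p(U_y\psi)-U_y\p(B\psi)+B\p f_1-U_y\p I\tilde f-(\ka-1)U_y\p\p_yw_2\\
&+[\Ll_1,B\p]w_1-[\Ll_1,U_y\p]Iw_2,
\end{align*}
with $\p_yP=N=0$ at $y=0$. The terms with two factors $\p$ cancel, because
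\[
B\p(F\psi)-F\p(B\psi)=\big(B[\p,F]-F[\p,B]\big)\psi.
\]
Moreover $[\Ll_\nu,F\p]=[\Ll_\nu,F]\p-F[\p,U]\p$. By Lemma \ref{prod} and \eqref{comm}, the norm $\|K^{-3}\cdot\|_0$ of both right sides is therefore at most $C\|K^{-3}\p w\|_1+C\|K^{-3}\p f\|_0$. Lemma \ref{energy} with $\theta=-2$ and \eqref{K} give
\begin{equation}\label{e3}
\|K^{-1}(P,N)\|_0\lesssim|w(0)|_{1,0}+\Ga^{-3/2}\big(\|w\|_1+\|f\|_0\big).
\end{equation}
For large $\Ga$, the proposition follows from \eqref{e0}--\eqref{e3}. \hfill$\square$

\section{The Gevrey Estimates of $U$ and $B$}\label{s5}
\textbf{Proof of Proposition \ref{p2}.}
Assume $\eta_*\le1$ and put $\Hh=\|[D_x]^7W\|_1$. From \eqref{emb} and Young's inequality,
\begin{equation}\label{tame}
|\N(W)|_{3,1}\lesssim\E^2,\qquad|\N(W)|_{4,1}\lesssim\mu\E|W|_{5,1},\qquad|\N(W)|_{6,0}\lesssim\mu\E|W|_{7,1}.
\end{equation}
In particular, Proposition \ref{p1} applies with a fixed $M_0$.

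\emph{Step 1. High frequencies.} We have
\[
\big|[\xi]^7-[\xi']^7\big|\,|m(\xi')|\lesssim[\xi-\xi'][\xi']^7+[\xi-\xi']^7[\xi'].
\]
Hence
\[
[D_x]^7\Q(F,G)=F\p[D_x]^7G-G_y\p I[D_x]^7F+R,\qquad|R|_{0,0}\lesssim|F|_{7,1}|G|_{2,1}+|F|_{2,1}|G|_{7,1}.
\]
So $w=[D_x]^7W$ solves \eqref{lin} with $f=(\Ga+1)w+R'$ and $\|R'\|_0\lesssim\Hh$. Proposition \ref{p1} yields
\[
\Hh\le C\eta+C\Ga^{1/2}\|[\mu D_x]^{-1/3}w\|_0+C\Ga^{-1/2}\Hh.
\]
Fix $\Ga$ so that the last term is absorbed. From now on constants may depend on $\Ga$. Let $\Pi$ be the projection on the frequencies $\mu[\xi]\le L_0$. At all other frequencies $[\mu\xi]\ge L_0$. For a large fixed $L_0$ we obtain
\begin{equation}\label{high}
\Hh\lesssim\eta+\|\Pi w\|_0.
\end{equation}

\emph{Step 2. Low frequencies.} Duhamel's formula reads
\begin{equation}\label{duh}
(e^{\Phi}W)(\tau)=e^{-\Ga\Lambda\tau}e^{\tau\A}(e^\Phi W)(0)+\int_0^\tau e^{-\Ga\Lambda(\tau-\tau')}e^{(\tau-\tau')\A}(e^\Phi\N(W))(\tau')\,d\tau'.
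\end{equation}
Lemma \ref{heat} applies, since the second components have zero integral. We use it at each frequency, with Young's inequality in time. We have $\Lambda\ge\mu^s$ and $\Pi\Lambda^{-1}\le L_0(\mu[D_x])^{-1}$, so \eqref{tame} gives
\[
\|\Pi w\|_0\lesssim\mu^{-s/2}\eta+\mu^{-1}\|[D_x]^6\N(W)\|_0\lesssim\mu^{-s/2}\eta+\E\Hh.
\]
For small $\eta_*$, this and \eqref{high} imply $\Hh\lesssim\mu^{-s/2}\eta$.

\emph{Step 3. Normal derivatives.} By \eqref{duh}, Lemma \ref{heat} and \eqref{tame},
\[
|W(\tau)|_{4,2}\lesssim\eta+\mu\E\int_0^\tau|W|_{5,1}\,d\tau'+\mu\E\int_{(\tau-1)_+}^\tau(\tau-\tau')^{-3/4}|W|_{5,1}\,d\tau'.
\]
The first integral is at most $\tau_1^{1/2}\Hh\lesssim\mu^{-s}\eta$. In the second we interpolate, $|W|_{5,1}\le\E^{2/3}|W|_{7,1}^{1/3}$, and use H\"older's inequality with exponents $\frac65$ and $6$. This bounds it by $C\Hh^{1/3}\lesssim\mu^{-s/6}\eta^{1/3}$. Since $s\le1$, the proposition follows. \hfill$\square$

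\section{Ill-posedness Beyond Gevrey $\frac32$}\label{s6}
\subsection{An indefinite energy}
We use the finite part integral
\[
\Pf(f)=\int_0^\infty\frac{f(z)+f(-z)-2f(0)}{z^2}\,dz=\mathrm{p.v.}\int_\R\frac{f'(z)}z\,dz.
\]
Fix an even smooth function $\varrho$, positive on $(-1,1)$ and zero elsewhere, with $\int\varrho=1$. In this section $\|\cdot\|$ is the unweighted $L^2$ norm in the normal variable.

Let $g(t,z)>0$ be smooth and even in $z$, and suppose that $\alpha=g_z/g$ satisfies $\alpha_z\le0$. Given $z_0>1$, consider real solutions of
\begin{equation}\label{model}
\left\{\begin{aligned}
&w_t-w_{zz}=-gr+F&&(z>-z_0),\qquad w=0\quad(z\le-z_0),\\
&r_t-\ka r_{zz}+2\ka j-2\ka\alpha_zr=z^2gw&&(z\in\R),\qquad j:=r_z/z.
\end{aligned}\right.
\end{equation}
We assume that $g$ and $\alpha_z$ grow at most polynomially, that $F\in L^2_{t,z}$, and that $r,j\in L^2_tH^2_z\cap H^1_tL^2_z$ with every polynomial weight.

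\begin{Lemma}\label{lyap}
There are $\ga_0,c_0,C>0$, depending only on $\ka$, with the following property. Let $0<\ga\le\ga_0$, $\sup_t\|g-1\|_{C^4([-1,1])}\le c_0\ga$ and $w|_{t=0}=0$. Then
\begin{multline*}
-\Pf(r^2)|_{t=0}+\ga\int_0^Te^{-2\ga t}\|w\|^2dt\le\frac3\ga\int_0^Te^{-2\ga t}\|F\|^2dt\\
+Ce^{-2\ga T}\big(\|w(T)\|^2+r(T,0)^2+\|j(T)\|_{L^2(-1,1)}^2\big).
\end{multline*}
\end{Lemma}
\begin{proof}
Write $\bar w=\int\varrho w$ and $\bar r=\int\varrho r$. We have $|r(z)-r(0)|\le|z|^{3/2}\|j\|_{L^2(-|z|,|z|)}$, and in particular $|\bar r-r(0)|\le\|j\|$. Split the integral defining $\Pf(r^2)$ at $z=L\ge1$, and use $r(z)^2-r(0)^2\ge2r(0)(r(z)-r(0))$ for $|z|\le L$. This gives
\begin{equation}\label{Plow}
\Pf(r^2)\ge-\frac3Lr(0)^2-CL^2\|j\|_{L^2(-L,L)}^2.
\end{equation}
Splitting at $z=1$ and using $\alpha_z\le0$, we find similarly
\[
\Pf(\alpha_zr^2)\le C\|\alpha_z\|_{C^2([-1,1])}\big(r(0)^2+\|j\|^2\big)\le Cc_0\ga\big(\bar r^2+\|j\|^2\big).
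\]

Let $\mathsf E=\|w\|^2+\Pf(r^2)$. Observe that $r(r_{zz}-2j)=z(rj)_z-rj-z^2j^2$ and $\Pf(zf_z-f)=0$. The two coupling terms $\mp\int grw$ cancel, so
\[
\tfrac12\mathsf E'=-\|w_z\|^2-\ka\|j\|^2+2\ka\Pf(\alpha_zr^2)+\int Fw.
\]
Next, test both equations with $\varrho$:
\[
\bar w'=-\bar r+O\big(\|w\|+\|F\|+\|j\|+c_0|\bar r|\big),\qquad\bar r'=O\big(\|w\|+\|j\|+|\bar r|\big).
\]
For small $c_0$ and $\ga\le1$, there is therefore $C_0\ge1$, depending only on $\ka$, such that
\[
(\bar w\bar r)'-2\ga\bar w\bar r\le-\tfrac12\bar r^2+C_0\big(\|w\|^2+\|j\|^2+\|F\|^2\big).
\]

Put $\mathsf Q=-\mathsf E-\frac\ga{2C_0}\bar w\bar r$. Combining the above with $2\|F\|\|w\|\le\frac\ga2\|w\|^2+\frac2\ga\|F\|^2$, we get
\[
\mathsf Q'-2\ga\mathsf Q\ge(2\ka-C\ga L^2)\|j\|^2+\ga\Big(\frac1{4C_0}-\frac{12}L-Cc_0\Big)\bar r^2+\ga\|w\|^2-\frac3\ga\|F\|^2.
\]
Choose $L$ large, then $c_0$ and $\ga_0$ small, so that the first two coefficients are positive. Multiply by $e^{-2\ga t}$, integrate, and bound $\mathsf Q(T)$ from above by \eqref{Plow} with $L=1$.
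\end{proof}

\subsection{Growth of one Fourier mode}
Fix an even log-concave $g_0\in C_c^\infty(\R)$, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$. Put $z=y-1$ and $b_*=zg_0(z)$.

Let $G(t,|\cdot|)$ solve $G_t=\ka\Delta G$ in $\R^3$ with data $g_0(|\cdot|)$, and regard $G$ as an even function of $z$. Convolution preserves log-concavity \cite{Pr}, so $G(t,\cdot)$ is positive and log-concave for $t>0$. The function $zG$ solves the one dimensional heat equation. Thus $b^s$ is the sum of $\beta zG$ and its reflection in $y=0$.

The Fourier mode $n$ of a perturbation of $(0,b^s)$ satisfies
\begin{equation}\label{mode}
\p_tu_n-\p_y^2u_n=in(b^sb_n-b^s_yIb_n)+f_1,\qquad\p_tb_n-\ka\p_y^2b_n=in\,\p_y(b^sIu_n)+f_2,
\end{equation}
with $u_n=\p_yb_n=0$ at $y=0$. Let $\varsigma=\varrho*\max\{z,0\}$, and define
\[
\ell=(\beta n)^{-1/3},\qquad\chi_n=\p_y\big(\ell g_0(z)\varsigma(z/\ell)\big).
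\]
For large $k$ put
\[
T=(\log k)^{-2},\qquad\ga=\ga_0(\beta k)^{2/3},\qquad\|f\|_\ga^2=\int_0^Te^{-2\ga t}\|f\|^2dt.
\]

\begin{Proposition}\label{p3}
Fix $L\ge1$. There is $C$ such that the following holds for large $k$, $k\le n\le k^L$ and $a\ge0$. The solution of \eqref{mode} with data $(0,a\chi_n)$ satisfies
\[
a+\|(u_n,b_n)\|_\ga\le k^C\Big(\|f\|_\ga+e^{-\ga T}\sup_{t\le T}\|u_n\|\Big).
\]
\end{Proposition}
\begin{proof}
We write $o_k$ for quantities that are $O(k^{-m})$ for every $m$, uniformly in $n$ and $t\le T$. For times up to $2T$, the heat kernel and its derivatives are $o_k$ outside any fixed neighborhood of the origin. Put
\[
g(t,z)=G(t+e^{-1/T},z),\qquad\B=\beta zg.
\]
The small shift in time makes $g$ positive at $t=0$. The following functions are $o_k$, with any number of derivatives and any polynomial weight:
\begin{equation}\label{negl}
b^s-\B\ \text{ on }y\ge0,\qquad\B\ \text{ on }y\le\tfrac38,\qquad g-1\ \text{ on }|z|\le\tfrac18.
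\end{equation}

\emph{Step 1. Removing the wall.} Let $w=iu_n$ and $\Psi=Iw$, both extended by zero to $y<0$. Solve on the whole line
\[
\phi_t-\ka\phi_{yy}=n\B\Psi,\qquad\phi|_{t=0}=a\ell g(0,z)\varsigma(z/\ell).
\]
Set $S=a+\|w\|_\ga$. The source is bounded in $H^1(\R)$ by $Cn\|w\|$, and by $o_k\|w\|$ on $y\le\frac38$. The data vanish for $y\le1-\ell$. Duhamel's formula therefore gives
\begin{equation}\label{phi}
\begin{gathered}
\big\|\|\phi\|_{H^1}\big\|_{L^2(e^{-2\ga t}dt)}\le k^CS,\qquad\big\|\|\phi\|_{H^2(0,1/4)}\big\|_{L^2(e^{-2\ga t}dt)}\le o_kS,\\
\|\phi(T)\|_{H^2}\le k^C\big(a+\sup_{t\le T}\|w\|\big).
\end{gathered}
\end{equation}
Let $\vartheta$ be a smooth cutoff, zero for $y\le\frac18$ and one for $y\ge\frac14$. The function $\tilde b=b_n-\p_y(\vartheta\phi)$ satisfies the Neumann condition, has data of size $o_ka$, and solves
\[
\tilde b_t-\ka\tilde b_{yy}=n\p_y\big((b^s-\vartheta\B)\Psi\big)+\ka\p_y(2\vartheta'\phi_y+\vartheta''\phi)+f_2.
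\]
Hence $\|\tilde b\|_\ga\le\|f\|_\ga+o_kS$. Since $Ib_n=\vartheta\phi+I\tilde b$, it follows from \eqref{mode}, \eqref{negl} and \eqref{phi} that
\begin{equation}\label{weq}
w_t-w_{yy}=-n(\B\phi_y-\B_y\phi)+F\quad(y>0),\qquad\|F\|_\ga\le k^C\|f\|_\ga+o_kS.
\end{equation}

\emph{Step 2. Reduction to \eqref{model}.} For $z\ne0$ let $A=\B_y/\B=1/z+\alpha$, where $\alpha=g_z/g$. Since $\B$ solves the heat equation, $A_t=\ka(A_{yy}+2AA_y)$. Therefore $\tilde r=\phi_y-A\phi$ satisfies
\[
\tilde r_t-\ka\tilde r_{yy}-2\ka A_y\tilde r=n\B w.
\]
Put $r=z\tilde r=z\phi_z-\phi-z\alpha\phi$. Then $\B\phi_y-\B_y\phi=\beta gr$, and
\[
r_t-\ka r_{zz}+2\ka j-2\ka\alpha_zr=n\beta z^2gw,\qquad j=\frac{r_z}z=\phi_{zz}-\frac\alpha z(z\phi)_z-\alpha_z\phi.
\]
For fixed $k$, the function $\alpha$ is smooth and odd, and all its derivatives grow at most polynomially. Also $\phi\in L^2_tH^4\cap H^1_tH^2$ with every polynomial weight. So $r$ and $j$ have the regularity required above.

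Now rescale $z$ by $\ell$, $t$ by $\ell^2$ and $r$ by $\ell$. The real and imaginary parts of $(w,r)$ then solve \eqref{model}. The rescaled rate is $\ga\ell^2=\ga_0(k/n)^{2/3}\in[\ga_0k^{-L},\ga_0]$. By \eqref{negl}, Lemma \ref{lyap} applies.

\emph{Step 3. The initial energy is negative.} In the rescaled variables, $r|_{t=0}=agr_*$, where $r_*=z\varsigma'-\varsigma$. This function is supported in $[-1,1]$ and satisfies $r_*'=z\varrho$. So $r_*<0$ on $(-1,1)$ and
\[
\Pf(r_*^2)=2\int r_*\varrho<0.
\]
Since $g=1+o_k$, we get $-\Pf(r^2)|_{t=0}\ge ca^2$. Lemma \ref{lyap}, \eqref{phi} and \eqref{weq} now give
\[
S\le k^C\Big(\|f\|_\ga+o_kS+e^{-\ga T}\big(a+\sup_{t\le T}\|w\|\big)\Big).
\]
As $e^{-\ga T}=o_k$, the terms containing $S$ and $a$ on the right are absorbed. Finally $\|b_n\|_\ga\le k^CS+\|f\|_\ga$ by Step 1.
\end{proof}

\subsection{Proof of Theorem \ref{th2}}
Let $a_k=\exp(-k^{2/3}(\log k)^{-3})$. Every Sobolev norm of $\chi_k$ is bounded by a power of $k$, and $\int\chi_k=0$. For every $C$, $\de$ and $\si>\frac32$,
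\begin{equation}\label{ak}
k^Ca_ke^{\de k^{1/\si}}\to0,\qquad k^{-C}a_ke^{\ga T}\to\infty.
\end{equation}

\textbf{1)} Take $u_0=0$, and let $b_0$ have Fourier transform $a_{|k|}\chi_{|k|}$ for large $|k|$ and zero otherwise. By \eqref{ak}, $b_0\in G^\si_\de$ for all $\si>\frac32$ and $\de>0$. Almost every Fourier mode of a weak solution is the unique solution of \eqref{mode} with $f=0$. Proposition \ref{p3} gives $\sup_{t\le T}\|u_k\|\ge k^{-C}a_ke^{\ga T}$. The first equation in \eqref{mode} gives $\sup_{t\le T}\|u_k\|\le Ck\|b_k\|_{L^2(0,T;L^2)}$. Hence $\|b_k\|_{L^2(0,T;L^2)}\to\infty$, while $T=(\log k)^{-2}\to0$. This contradicts Plancherel's theorem.

\textbf{2)} Take $b_0^k=\beta b_*+2a_k\chi_k\cos kx$. These data converge as claimed, by \eqref{ak}. Suppose that a $\frac{2\pi}k$-periodic solution satisfies \eqref{infl}, and let $V=(u,b-b^s)$. Its modes solve \eqref{mode}, where $f$ is the corresponding mode of $\N(V)$, taken with $\p=\p_x$.

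All nonzero frequencies of $V$ are at least $k$. By \eqref{infl}, their sum is $o_k$ in $H^1_x(X^2)$. The mean of $V$ solves a heat equation with zero data, whose source is quadratic in the nonzero modes. So it is $o_k$ in $X^1$. Since $|I\p_xV|\le y^{1/2}\|\p_xV\|_{L^2_y}$, we obtain
\[
\|\N(V)\|_{L^2(\Omega)}\lesssim\|V\|_{L^\infty_x(X^1)}\|\p_xV\|_{L^2(\Omega)}\le o_k\|\p_xV\|_{L^2(\Omega)}.
\]
Let $L=2\si'$, and let $V^\flat$ be the part of $V$ with frequencies $k\le|n|\le k^L$. By \eqref{infl}, $\|\p_xV\|_{L^2}\le k^L\|V^\flat\|_{L^2}+e^{-k}$.

Apply Proposition \ref{p3} with $a=a_k$ for $n=k$, and with $a=0$ for $k<n\le k^L$. Negative frequencies follow by conjugation. Summing the squares, with $\|\cdot\|_\ga$ now including the $L^2$ norm in $x$, we find
\[
a_k+\|V^\flat\|_\ga\le k^C\big(o_k\|V^\flat\|_\ga+e^{-k}+e^{-\ga T}\big).
\]
Thus $a_k\le k^Ce^{-\ga T}$ for a larger $C$, contradicting \eqref{ak}. \hfill$\square$

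\section{Blow-up for Small Data}\label{s7}
\textbf{Proof of Theorem \ref{th3}.}
Let $a(t,y)=-\p_xu(t,0,y)$ and $A=Ia$. Since $u$ is odd in $x$,
\begin{equation}\label{a}
a_t=a_{yy}+a^2-Aa_y,\qquad a|_{y=0}=0.
\end{equation}
Locally in time, $a\in L^\infty L^2\cap L^2H^1$ and $|A|\lesssim y^{1/2}$. This justifies the integrations by parts below.

Let $\varphi=y/(1+y^3)$ and $\psi=-y^3/(1+y^3)^2$. Then
\[
\psi'-\frac{\psi^2}\varphi=\frac{2y^5-3y^2}{(1+y^3)^3}\ge\frac{2y^5-4y^2}{(1+y^3)^3}=\frac{\varphi''}3.
\]
Expanding $\int\varphi\,(a+\psi A/\varphi)^2\ge0$ gives $\int\varphi''A^2\le3\int\varphi a^2$. Hence
\begin{equation}\label{hardy}
\int\varphi\,(a^2-Aa_y)=2\int\varphi a^2-\frac12\int\varphi''A^2\ge\frac12\int\varphi a^2.
\end{equation}
By scaling, the same holds with $R\varphi(y/R)$ in place of $\varphi$.

For $R^2<T$ define
\[
\Theta_R=\frac y{1+(y/R)^3}\Big(1-\frac{t^2}{R^4}\Big)_+^2,\qquad Z(R)=\iint\Theta_Ra^2\,dy\,dt.
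\]
By dominated convergence, there is $R_0$, depending only on $a_0/m_0$, such that $\int\Theta_R(0,y)a_0\,dy\ge m_0/2$ for $R\ge R_0$. Testing \eqref{a} with $\Theta_R$ and using \eqref{hardy}, we get
\[
\frac{m_0+Z(R)}2\le\iint|a|\,|(\p_t+\p_y^2)\Theta_R|\le\big(RZ'(R)\big)^{1/2}\Big(\iint_{t<R^2}\frac{|(\p_t+\p_y^2)\Theta_R|^2}{R\,\p_R\Theta_R}\Big)^{1/2}.
\]
The last integral is independent of $R$, by scaling. At $R=1$,
\[
R\,\p_R\Theta_R=\frac{3y^4(1-t^2)^2}{(1+y^3)^2}+8t^2(1-t^2)\varphi.
\]
So that integral is bounded by $C\int\big(\varphi+(y^3-2)^2(1+y^3)^{-4}\big)dy<\infty$.

We conclude that $(m_0+Z)^2\le CRZ'$ for $R_0\le R<\sqrt T$. Integrating the derivative of $-(m_0+Z)^{-1}$ gives $\log(R/R_0)\le C/m_0$, which proves the theorem. \hfill$\square$

\section{Optimality of the Time Scale}\label{s8}
We use \eqref{W} with $\mu=1$, $\p=\p_x$ and $B=0$. For every $\ep'$, the function $\ep'\bar U$ is a steady solution. The linearization at this solution acts on the mode $n$ as $L_{\ep'n}$, where
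\[
L_p=\A_1-ipM,\qquad Mf=\bar Uf-\bar U'If.
\]
We show that this steady solution is unstable to long waves.

\begin{Lemma}\label{long}
There are $p_0,d>0$ such that the following holds for $0<p\le p_0$. The operator $L_p$ has an eigenvalue $\lambda(p)$ with $\operatorname{Re}\lambda(p)\ge\frac12dp^2$, and an eigenfunction $e_p$ with $1\lesssim\|e_p\|_{X^0}\lesssim\|e_p\|_{X^2}\lesssim1$. There is a uniformly bounded projection $\Pi_p$ of $X^0$ onto $\mathbb Ce_p$, commuting with $e^{\tau L_p}$, such that $\|e^{\tau L_p}(1-\Pi_p)\|\lesssim e^{-\tau/8}$.
\end{Lemma}
\begin{proof}
The operator $M$ is bounded on $X^0$ and on $X^1$. So $e^{L_p}$ depends analytically on $p$ in operator norm. By \eqref{gap}, the spectrum of $e^{L_0}$ consists of the simple eigenvalue $1$ and a subset of the disc of radius $e^{-1/4}$. Perturbation of the Riesz projection gives $\Pi_p$, $e_p$ and $\lambda(p)$, analytic in $p$, together with the decay estimate. The $X^2$ bound follows from Lemma \ref{heat} and Duhamel's formula.

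It remains to compute $\lambda$ to second order. Write
\[
e_p=\bar U-ip\,\bar UH+O(p^2),\qquad\lambda(p)=-icp+dp^2+O(p^3).
\]
Since $\int y\A_1f=0$, comparison of powers of $p$ gives
\begin{equation}\label{pert}
-\A_1(\bar UH)=(M-c)\bar U,\qquad d\int y\bar U=-\int y(M-c)(\bar UH).
\end{equation}
Let $M^*$ be the unweighted transpose of $M$, and put $\varpi=y\bar U$. A direct calculation gives
\[
\rho_1:=\frac{M\bar U}{\bar U}=\frac{2e^{-y^2/4}-2+y^2}y,\qquad\rho_2:=\frac{M^*y}y=2\Big(y+\frac1y\Big)e^{-y^2/4}.
\]
The numerator of $\rho_1$ is strictly convex and vanishes at $0$, so $\rho_1$ is strictly increasing. Also $\rho_2'=(1-y^2-2y^{-2})e^{-y^2/4}<0$. By \eqref{pert}, both functions have mean $c$ with respect to $\varpi\,dy$. Hence the primitives $F_i=I((\rho_i-c)\varpi)$ satisfy $F_1<0<F_2$ on $(0,\infty)$.

Since $y\A_1(\bar UH)=(\varpi H')'$, the first equation in \eqref{pert} gives $\varpi H'=-F_1$. The second then gives
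\[
d\int\varpi=-\int F_2'H=\int F_2H'=-\int\frac{F_1F_2}\varpi>0.\qedhere
\]
\end{proof}

\textbf{Proof of Theorem \ref{th4}.}
Let $s=1/\si$. Fix an integer $J$ with $\de'J^s\ge6\de$, and put $p_*=p_0/(2J)$ and $\ga=dp_*^2/4$. For a small fixed $c_1>0$, set
\[
\ep'=c_1\ep,\qquad k=\lceil p_*/\ep'\rceil,\qquad\tau_*=3\de k^s/\ga.
\]
Then $\tau_*\le C\ep^{-s}$. Take
\[
u_0=\ep'\bar U+2e^{-2\de k^s}\operatorname{Re}\big(e^{ikx}e_{\ep'k}\big),\qquad b_0=0.
\]
These data are admissible, and their norm is at most $\ep$ when $\ep$ is small.

Suppose that a solution satisfies $E_{\si,\de'}\le1$ for $\tau\le\tau_*$. By the uniqueness in Theorem \ref{th1}, it is $\frac{2\pi}k$-periodic and $b\equiv0$. Let $V=U-\ep'\bar U$, and let $V_j$ be its coefficient at the frequency $jk$. Then
\[
\p_\tau V_j=L_{\ep'jk}V_j+f_j,\qquad f=-\Q(V,V).
\]
The sum of the nonzero modes of $V$ is $O(e^{-\de'k^s/2})$ in $H^1_x(X^2)$. The mean $V_0$ has zero data and a source that is quadratic in the nonzero modes. By Lemma \ref{heat}, $\|V_0\|_{X^1}\lesssim(1+\tau_*)e^{-\de'k^s}$. Separating the frequencies above $Jk$, we obtain
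\begin{equation}\label{fj}
\|f\|_{L^2_x(X^0)}\lesssim\|V\|_{L^\infty_x(X^1)}\|\p_xV\|_{L^2_x(X^0)}\lesssim e^{-\de'k^s/2}\Big(k\sum_{j=1}^J\|V_j\|_{X^0}+e^{-3\de k^s}\Big).
\end{equation}

For $1\le j\le J$ we have $p_*\le\ep'jk\le p_0$, and so $\operatorname{Re}\lambda(\ep'jk)\ge2\ga$. Integrate the equation for $\Pi_{\ep'jk}V_j$ backward from $\tau_*$. Integrate the complementary part forward from $\tau=0$, where it vanishes. Lemma \ref{long} gives
\[
\sup_{\tau\le\tau_*}e^{-\ga\tau}\|V_j\|_{X^0}\lesssim e^{-\ga\tau_*}+\sup_{\tau\le\tau_*}e^{-\ga\tau}\|f_j\|_{X^0},
\]
with a constant independent of $k$. Sum over $j$ and use \eqref{fj}. For large $k$, the terms containing $V_j$ on the right are absorbed. Evaluating the left side at $\tau=0$, we obtain $e^{-2\de k^s}\lesssim e^{-3\de k^s}$. This is false for small $\ep$, and the proof is complete. \hfill$\square$

\end{document}
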